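\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\operatorname{\mathbf{E}}}
\renewcommand{\Pr}{\operatorname{\mathbf{Pr}}}
\newcommand{\bits}{\{-1,1\}}
\newcommand{\bn}{\bits^n}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dchow}{d_{\mathrm{Chow}}}
\newcommand{\chow}{\vec{\chi}}
\newcommand{\one}{\mathbf{1}}

\title{A short solution of the Chow Parameters Problem\\
and an optimal robust Chow theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

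\begin{document}
\maketitle

\begin{abstract}
A linear threshold function (LTF) $f:\bn\to\bits$ is determined by its
\emph{Chow parameters}, the $n+1$ Fourier coefficients of degree at most one.
De, Diakonikolas, Feldman and Servedio \cite{DDFS14} showed that an LTF
$\eps$-close to $f$ can be computed from approximate values of these parameters
in time $\tilde O(n^2)\cdot(1/\eps)^{O(\log^2(1/\eps))}$.

We give a short, elementary proof of their theorem, which also improves the
running time to $\tilde O(n^2)\cdot(1/\eps)^{O(\log\log(1/\eps))}$. As a
consequence, every LTF has an $\eps$-approximator with integer weights at most
$\sqrt n\cdot(1/\eps)^{O(\log\log(1/\eps))}$. We also obtain the optimal
relation between Chow distance and $L_1$-distance for LTFs, up to the constant
in the exponent.

The proof has two parts. (1) By Diophantine approximation, any long weight
vector can be shortened at almost no cost in a certain convex loss.
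(2) This loss depends on $f$ only through its Chow parameters, so it can be
minimized by subgradient descent. The only outside theorem we use is
Hoeffding's inequality.
\end{abstract}

\section{Introduction}

\subsection{Background and motivation.}

We write points of $\bn$ as $x=(x_0,x_1,\dots,x_n)$ with a dummy coordinate
$x_0=1$. In this notation a \emph{linear threshold function} (LTF) is a function
$f(x)=\sign(w\cdot x)$ with $w\in\R^{n+1}$, where $\sign(0)=1$. The
\emph{Chow vector} of a function $g:\bn\to\R$ is
\[
\chow_g=\E[g(x)\,x]\in\R^{n+1},
\]
where $x$ is uniform. Chow \cite{Cho61} proved that no other Boolean function
has the same Chow vector as a given LTF. The \emph{Chow Parameters Problem} asks
for an algorithmic version of this fact: from an approximation to $\chow_f$,
find the weights of an LTF that agrees with $f$ on most inputs.

\medskip\noindent{\bf Prior work.}
The problem has a long history in circuit design, voting theory and learning
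theory, which is surveyed in \cite{OS11}. Goldberg \cite{Gol06} and Servedio
\cite{Ser07} bounded the precision that suffices to determine an arbitrary LTF
approximately. O'Donnell and Servedio \cite{OS11} found the first algorithm that
runs in polynomial time for each fixed error $\eps$; its dependence on $1/\eps$
is doubly exponential. De, Diakonikolas, Feldman and Servedio \cite{DDFS14}
reduced the time to $\tilde O(n^2)\cdot(1/\eps)^{O(\log^2(1/\eps))}$.
Diakonikolas and Kane \cite{DK19} extended the theory to polynomial threshold
functions, with much weaker bounds. For LTFs we know of no later proof that
simplifies or improves on \cite{DDFS14}. The recent learning algorithm of
Diakonikolas, Iakovidis and Ma \cite{DIM26}, for example, uses the results of
\cite{DDFS14} with their original bounds.

\subsection{Our results.}

We prove the main theorem of \cite{DDFS14}, with $\log\log(1/\eps)$ in place of
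$\log^2(1/\eps)$. Throughout, $\|\cdot\|$ is the Euclidean norm,
$\dist(f,g)=\E|f(x)-g(x)|$, and $\log\log(1/\eps)$ is read as $1$ whenever it is
smaller than $1$.

\begin{theorem}[Main]\label{thm:main}
There are a function $\kappa(\eps)=\eps^{O(\log\log(1/\eps))}$ and a randomized
algorithm with the following guarantee. Its input consists of
$\eps,\delta\in(0,1/2)$ and a vector $\vec\alpha$ with
$\|\vec\alpha-\chow_f\|\le\kappa(\eps)$ for some LTF $f:\bn\to\bits$. It uses
\[
\tilde O(n^2)\cdot(1/\eps)^{O(\log\log(1/\eps))}\cdot\log(1/\delta)
\]
bit operations and returns $v\in\Z^{n+1}$. With probability at least $1-\delta$,
the LTF $f^*(x)=\sign(v\cdot x)$ satisfies $\dist(f,f^*)\le\eps$.
\end{theorem}

The weights that the algorithm returns are small, which gives the following
improvement of \cite[Theorem~2]{DDFS14}.

\begin{theorem}[Low-weight approximation]\label{thm:lowwt}
For every LTF $f:\bn\to\bits$ and $\eps\in(0,1/2)$ there is $v\in\Z^{n+1}$ with
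$\dist(f,\sign(v\cdot x))\le\eps$ and
$\|v\|\le\sqrt n\cdot(1/\eps)^{O(\log\log(1/\eps))}$.
\end{theorem}

The dependence on $\eps$ matches the lower bound
$(1/\eps)^{\Omega(\log\log(1/\eps))}$ that follows from H{\aa}stad's
construction \cite{Has94}; see \cite[Section~1.2]{DDFS14}.

\medskip\noindent{\bf Techniques.}
The proof in \cite{DDFS14} develops a geometric method of Goldberg \cite{Gol06}.
It first reduces the dimension, using the critical index and the Berry--Esseen
theorem. It then rotates hyperplanes and applies Cramer's rule, to replace a
hyperplane that passes near many vertices of the cube by one that passes through
almost all of them. Finally it repeats this construction along a chain of affine
subspaces, tracking two centers of mass. We need none of these steps. We follow
one weight vector and one convex function of it, and show that the vector can be
shortened until its norm no longer depends on $n$.

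\subsection{The main structural result.}

\begin{definition}
Let $\ell(z)=\max\{1,|z|\}-z$. The \emph{loss} of $w\in\R^{n+1}$ with respect to
$f:\bn\to\bits$ is
\begin{equation}\label{eq:loss}
L_f(w)=\E\big[\ell\big(f(x)\,w\cdot x\big)\big]
      =\E\big[\max\{1,|w\cdot x|\}\big]-w\cdot\chow_f .
\end{equation}
\end{definition}

The first expression is a variant of the hinge loss, and it bounds the error of
$\sign(w\cdot x)$. The second shows that $\chow_f$ is all one needs to know in
order to evaluate it. Every LTF has a vector of loss zero, but that vector may
be very long. Our structural result says that a short vector does almost as well.

\begin{theorem}[Main structural result]\label{thm:struct}
Let $f:\bn\to\bits$ be an LTF, let $k\ge1$ be an integer, and put
$B_k=(30k)^{12k}$. There is $w\in\R^{n+1}$ with $\|w\|\le B_k$ and
$L_f(w)\le 2^{1-k}$.
\end{theorem}

A robust form of Chow's theorem follows in a few lines. Write
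$\dchow(f,g)=\|\chow_f-\chow_g\|$.

\begin{corollary}[Robust Chow theorem]\label{cor:chow}
For every LTF $f$, every $g:\bn\to[-1,1]$ and every integer $k\ge1$,
\[
\dist(f,g)\le B_k\cdot\dchow(f,g)+2^{2-k}.
\]
In particular, for all sufficiently small $\gamma>0$, if $\dchow(f,g)\le\gamma$
then $\dist(f,g)\le2^{-\Omega(\log(1/\gamma)/\log\log(1/\gamma))}$.
\end{corollary}

The bound of \cite[Theorem~7]{DDFS14} is $2^{-\Omega(\sqrt[3]{\log(1/\gamma)})}$,
and that paper asks for the optimal one. It also shows, in its Section~7.2, that
no exponent of the form $\omega(\log(1/\gamma)/\log\log(1/\gamma))$ is possible.
Corollary~\ref{cor:chow} therefore answers the question.

\medskip\noindent{\bf Discussion.}
The plan of finding a well-behaved weight vector for $f$ goes back to
\cite{Ser07,DS09,OS11}. A margin statement similar to Theorem~\ref{thm:struct},
with norm $\exp(O(k^3))$, is deduced from the results of \cite{DDFS14} in
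\cite[Lemma~2.4]{DIM26}. We argue in the opposite direction and prove the margin
statement first.

Several ideas in our proof are borrowed. The use of simultaneous Diophantine
approximation to replace a vector by a smaller one with the same sign pattern is
due to Frank and Tardos \cite{FT87}. In the study of Chow parameters,
Diakonikolas and Kane \cite{DK19} already rescale the weights to make them
nearly integral. Our Lemma~\ref{lem:dioph} is an inverse Littlewood--Offord
statement in the spirit of the least common denominator of Rudelson and
Vershynin \cite{RV08}. Its proof combines three known arguments: the one behind
the ``zeroth inverse theorem'' of Tao and Vu \cite{TV09} (also used in
\cite{DDFS14}), Dirichlet's pigeonhole argument, and the characteristic function
method of Esseen and Hal\'asz \cite{Ess66,Hal77}. As far as we know, this
combination and the shortening step of Lemma~\ref{lem:shorten} are new.

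\subsection{The algorithmic component.}

The second ingredient finds a vector that competes with every short vector. It
applies to all Boolean functions.

\begin{theorem}[Main algorithmic result]\label{thm:alg}
Let $B\ge1$ and $q\ge2$ be integers and let $T=(Bq)^2$. There is a randomized
algorithm that takes $B$, $q$, $\delta\in(0,1/2)$ and a vector $\vec\alpha$ with
$\|\vec\alpha-\chow_f\|\le1/T$ for some $f:\bn\to\bits$, uses
$\tilde O(n^2T^3)\cdot\log(1/\delta)$ bit operations, and returns
$v\in\Z^{n+1}$. With probability at least $1-\delta$, we have
$\|v\|=O(\sqrt n\,T^3)$ and
\[
\Pr[f(x)\ne\sign(v\cdot x)]\le\min_{\|u\|\le B}L_f(u)+\frac{17}{q}.
\]
\end{theorem}

\noindent{\bf Discussion.}
We claim little novelty for this part. The algorithm is a variant of
{\tt ChowReconstruct} from \cite{DDFS14}, which is in turn related to
\cite{TTV09}. The function $L_f$ is a ``matching loss'' in the sense of
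\cite{AHW95}, and the connection between gradient descent on such losses and
Chow parameters is explicit in \cite{DGK+20}. Because Theorem~\ref{thm:struct}
supplies a short comparison vector, the usual analysis of subgradient descent
(as in \cite{Zin03}) can replace the special potential function of
\cite{DDFS14}.

\medskip\noindent{\bf Organization.}
Section~\ref{sec:prelim} lists the facts we use. Section~\ref{sec:struct} proves
Theorem~\ref{thm:struct}, Section~\ref{sec:alg} proves Theorem~\ref{thm:alg},
and Section~\ref{sec:main} deduces the remaining results.
Section~\ref{sec:concl} states two open problems.

\section{Mathematical Preliminaries}\label{sec:prelim}

\subsection{Probabilistic facts.}

The functions $x_0,\dots,x_n$ are orthonormal. Hence
$\E[(w\cdot x)^2]=\|w\|^2$, and $\|\chow_g\|\le1$ whenever $|g|\le1$.
Multiplying $x$ by an independent uniform sign gives a uniform point
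$y\in\bits^{n+1}$, so $|w\cdot x|$ and $|w\cdot y|$ have the same distribution.

\begin{fact}[Hoeffding \cite{Hoe63}]\label{fact:hoeffding}
If $X$ is a sum of independent random variables $X_j\in[-a_j,a_j]$, then
$\Pr[|X-\E X|\ge s]\le2\exp\big(-s^2/(2\sum_j a_j^2)\big)$ for every $s>0$.
\end{fact}

\subsection{Properties of the loss.}

We have $\ell(z)=\max\{0,\,1-z,\,-2z\}$. Thus $\ell$ is nonnegative, convex and
nonincreasing, it vanishes for $z\ge1$, and
\begin{equation}\label{eq:ell}
1-z\le\ell(z)\le1+2|z|.
\end{equation}
In particular $L_f$ is convex. Since $\ell(z)\ge1$ for $z\le0$,
\begin{equation}\label{eq:error}
\Pr[f(x)\ne\sign(w\cdot x)]\le L_f(w).
\end{equation}

\section{Proof of Theorem~\ref{thm:struct}}\label{sec:struct}

\subsection{Overview of the proof.}

Suppose that $w$ is long and has small loss. If $|w\cdot x|$ is rarely small, we
simply halve $w$. Otherwise $w\cdot x$ is concentrated near zero, and we show
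that this forces $w=(v+r)/t$, where $v$ is an integer vector, $r$ is very short,
and $1/t$ is at least $4$ but much smaller than $\|w\|$. In that case we halve
only $v$. For almost all $x$ the term $r\cdot x$ is tiny. At such a point,
either $v\cdot x=0$ and nothing changes, or $|v\cdot x|\ge1$ and there is margin
to spare.

\subsection{A Diophantine lemma.}

\begin{lemma}\label{lem:dioph}
Let $k\ge1$ and $M\ge16k$ be integers, and let $w\in\R^{n+1}$ satisfy
$\Pr[|w\cdot x|\le2]\ge2^{-k}$. Then there are $t\in[M^{-5k},1/4]$ and
$v\in\Z^{n+1}$ with $\|tw-v\|\le\sqrt k/M$.
\end{lemma}

\begin{proof}
Let $y$ be uniform on $\bits^{n+1}$, so that $\Pr[|w\cdot y|\le2]\ge2^{-k}$.
Write $\langle a\rangle$ for the distance from a real number $a$ to the nearest
integer.

\smallskip\noindent\emph{Step 1: at most $k$ weights control the others.}
Choose a maximal set $I\subseteq\{0,\dots,n\}$ such that
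$|\sum_{i\in I}c_iw_i|>2$ for every nonzero $c\in\{-1,0,1\}^I$. Once the
coordinates of $y$ outside $I$ are fixed, any two settings of the coordinates in
$I$ give values of $w\cdot y$ that differ by more than $4$. So at most one
setting has $|w\cdot y|\le2$, and therefore $|I|\le k$. By maximality, every
$w_j$ is within $2$ of a $\{-1,0,1\}$-combination of the weights $w_i$,
$i\in I$. Hence for all $j$ and all $t>0$,
\begin{equation}\label{eq:control}
\langle tw_j\rangle\le\sum_{i\in I}\langle tw_i\rangle+2t.
\end{equation}

\smallskip\noindent\emph{Step 2: many dilates are nearly integral in every
coordinate.}
Cut $[0,1)^I$ into at most $M^{2k}$ cubes of side $M^{-2}$. For each of the
$M^{3k}$ multiples $s$ of $M^{-3k-2}$ in $(0,M^{-2}]$, consider the point
$(sw_i\bmod1)_{i\in I}$. Some cube receives at least $M^k\ge2^{k+3}$ values of
$s$. Let $S$ consist of $J=2^{k+3}$ of these values. If $s>s'$ lie in $S$, then
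$t=s-s'$ lies in $[M^{-5k},M^{-2}]$, and \eqref{eq:control} gives
\begin{equation}\label{eq:sup}
\langle tw_j\rangle\le\frac{k+2}{M^2}\le\frac1{2M}\qquad\text{for all }j.
\end{equation}

\smallskip\noindent\emph{Step 3: one of them is nearly integral in Euclidean
norm.}
Whenever $|w\cdot y|\le2$, the angles $\pi Ms\,(w\cdot y)$ with $s\in S$ have
absolute value at most $2\pi/M\le\pi/3$, so their cosines are at least $1/2$.
Expanding the square below and using independence of the $y_j$, we get
\[
\sum_{s,s'\in S}\ \prod_{j=0}^n\cos\big(\pi M(s-s')w_j\big)
=\E\,\Big|\sum_{s\in S}\exp\big(\mathrm{i}\pi Ms\,(w\cdot y)\big)\Big|^2
\ge2^{-k}\Big(\frac J2\Big)^2=2J.
\]
The terms with $s=s'$ sum to $J$, and there are fewer than $J^2$ other terms.
So some difference $t=s-s'>0$ has $\prod_j\cos(\pi Mtw_j)\ge1/J$. Write
$tw=v+r$, where $v$ is a nearest integer vector to $tw$. Each $Mv_j$ is an
integer, and $|\pi Mr_j|\le\pi/2$ by \eqref{eq:sup}. Since
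$0\le\cos a\le\exp(-a^2/2)$ for $|a|\le\pi/2$,
\[
2^{-k-3}\le\prod_{j=0}^n|\cos(\pi Mtw_j)|=\prod_{j=0}^n\cos(\pi Mr_j)
\le\exp\big(-\pi^2M^2\|r\|^2/2\big).
\]
Thus $M^2\|r\|^2\le2(k+3)/\pi^2\le k$.
\end{proof}

\subsection{Shortening a weight vector.}

\begin{lemma}\label{lem:shorten}
Let $f:\bn\to\bits$, let $k\ge1$ be an integer, and let $w\in\R^{n+1}$ have norm
$R\ge B_k$. Then there is $w'\in\R^{n+1}$ with
\[
\|w'\|\le\tfrac34R\qquad\text{and}\qquad
L_f(w')\le\max\{L_f(w),2^{-k}\}+1/R.
\]
\end{lemma}

\begin{proof}
\noindent{\bf Case I:} $\Pr[|w\cdot x|\le2]<2^{-k}$. Take $w'=w/2$. For every
real $z$,
\[
2\ell(z/2)=\max\{2,|z|\}-z\le\ell(z)+\one[\,|z|\le2\,].
\]
Hence $2L_f(w')\le L_f(w)+2^{-k}$, which suffices.

\medskip\noindent{\bf Case II:} $\Pr[|w\cdot x|\le2]\ge2^{-k}$. Put
$M=\lfloor R^{1/(6k)}\rfloor$. Then
\begin{equation}\label{eq:M}
M\ge900k^2\qquad\text{and}\qquad M^{6k}\le R<(M+1)^{6k}\le\exp(6kM).
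\end{equation}
By Lemma~\ref{lem:dioph} we can write $tw=v+r$ with $v\in\Z^{n+1}$,
$\|r\|\le\sqrt k/M\le1$ and $4\le1/t\le M^{5k}\le R/2$. Define
\[
w'=w-\frac{v}{2t}=\frac{v/2+r}{t}=\frac w2+\frac r{2t}.
\]
The last expression shows that $\|w'\|\le R/2+R/4$.

To compare the losses, let $A$ be the event $|r\cdot x|>1/4$, and fix $x$
outside $A$. The number $f(x)\,v\cdot x$ is an integer, so there are two
possibilities.
\begin{itemize}
\item If $f(x)\,v\cdot x\le0$, then $f(x)\,w'\cdot x\ge f(x)\,w\cdot x$. As
$\ell$ is nonincreasing, the loss at $x$ does not increase.
\item If $f(x)\,v\cdot x\ge1$, then $f(x)\,w'\cdot x\ge(1/2-1/4)/t\ge1$. The new
loss at $x$ is zero.
\end{itemize}
Only the points of $A$ remain. By Fact~\ref{fact:hoeffding} and \eqref{eq:M},
\[
\Pr[A]\le2\exp\big(-M^2/(32k)\big)\le2\exp(-28kM)\le\frac1{4R^4}.
\]
Now \eqref{eq:ell} and the Cauchy--Schwarz inequality give
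\[
L_f(w')-L_f(w)\le\E\big[(1+2|w'\cdot x|)\one_A\big]
\le(1+2\|w'\|)\sqrt{\Pr[A]}\le2R\cdot\frac1{2R^2}=\frac1R.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:struct}]
Write $f(x)=\sign(w\cdot x)$. After increasing $w_0$ slightly and scaling $w$
up, we have $f(x)\,w\cdot x\ge1$ for all $x$, so $L_f(w)=0$. Apply
Lemma~\ref{lem:shorten} repeatedly until the norm is below $B_k$. The norms $R$
at which the lemma is applied are all at least $B_k$, and each is at most $3/4$
of the one before. So the process stops, and the errors $1/R$ sum to at most
$B_k^{-1}\sum_{j\ge0}(3/4)^j=4/B_k$. The final vector has loss at most
$2^{-k}+4/B_k\le2^{1-k}$.
\end{proof}

\section{The Algorithm and its Analysis}\label{sec:alg}

\subsection{The algorithm.}

We run subgradient descent on $L_f$ with step size $1/q$, rounding each step to
a fixed grid. Set
\[
K=T\big\lceil\sqrt{n+1}\,\big\rceil,\qquad
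m=\big\lceil2K^2\ln(2(n+1)T/\delta)\big\rceil,\qquad w^{(0)}=0.
\]
For $j=0,\dots,T-1$ do the following.
\begin{enumerate}
\item Define $g_j(x)=\sign(w^{(j)}\cdot x)$ if $|w^{(j)}\cdot x|>1$, and
$g_j(x)=0$ otherwise. Let $\vec\beta_j$ be the average of $g_j(x)\,x$ over $m$
fresh uniform points $x$.
\item Round $\vec\alpha-\vec\beta_j$ to a vector $d_j\in K^{-1}\Z^{n+1}$,
changing each coordinate by at most $1/K$.
\item Set $w^{(j+1)}=w^{(j)}+d_j/q$.
\end{enumerate}
Return the integer vector $v=qK\sum_{j<T}w^{(j)}$.

\subsection{Proof of Theorem~\ref{thm:alg}.}

By Fact~\ref{fact:hoeffding} and a union bound, with probability at least
$1-\delta$ every coordinate of every $\vec\beta_j$ is within $1/K$ of the
corresponding coordinate of $\chow_{g_j}$. Assume that this happens. The input,
the sampling and the rounding then each contribute an error of norm at most
$1/T$, so
\begin{equation}\label{eq:grad}
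\|d_j-(\chow_f-\chow_{g_j})\|\le3/T.
\end{equation}
As $T\ge4$, it follows that $\|d_j\|\le3$. Hence $\|w^{(j)}\|\le3T/q$ and
$\|v\|\le3KT^2=O(\sqrt n\,T^3)$.

Fix $u$ with $\|u\|\le B$. Since $B\le T/q$, we have $\|u-w^{(j)}\|\le4T/q$.
For every $x$,
\[
\max\{1,|u\cdot x|\}\ge\max\{1,|w^{(j)}\cdot x|\}+g_j(x)\,(u-w^{(j)})\cdot x,
\]
because the right side equals $1$ if $g_j(x)=0$ and equals $g_j(x)\,u\cdot x$
otherwise. Take expectations, and use \eqref{eq:loss}, then \eqref{eq:grad},
then the update rule:
\begin{align*}
L_f(w^{(j)})-L_f(u)
&\le(\chow_f-\chow_{g_j})\cdot(u-w^{(j)})\\
&\le d_j\cdot(u-w^{(j)})+\frac{12}q\\
&=\frac q2\Big(\|u-w^{(j)}\|^2-\|u-w^{(j+1)}\|^2\Big)
  +\frac{\|d_j\|^2}{2q}+\frac{12}q.
\end{align*}
When we average over $j$, the first term telescopes. By convexity,
$\bar w=\frac1T\sum_{j<T}w^{(j)}$ satisfies
\[
L_f(\bar w)-L_f(u)\le\frac{qB^2}{2T}+\frac9{2q}+\frac{12}q=\frac{17}q.
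\]
The output $v$ is a positive multiple of $\bar w$, so \eqref{eq:error} gives the
error bound.

It remains to count bit operations. Whatever the samples are, the coordinates of
$d_j$ are $O(1)$, so $qKw^{(j)}$ has integer coordinates of size $O(KT)$.
Evaluating $g_j$ at one point therefore costs $O(n\log(KT))$. To compute
$\vec\beta_j$ we count the values $+1$ and $-1$ in each coordinate with binary
counters, at constant amortized cost per increment. The remaining work is of
lower order, and it reads only $O(\log K)$ bits of each $\alpha_i$. The total is
$O(Tmn\log(KT))=\tilde O(n^2T^3)\cdot\log(1/\delta)$.\qed

\section{The Main Results}\label{sec:main}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:lowwt}]
Let $k=\lceil\log_2(38/\eps)\rceil$, $q=2^k$ and $B=B_k$. Then
\[
T=(Bq)^2=k^{O(k)}=(1/\eps)^{O(\log\log(1/\eps))}.
\]
Set $\kappa(\eps)=1/T$ and run the algorithm of Theorem~\ref{thm:alg}. Its
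running time is as claimed. By Theorem~\ref{thm:struct}, some $u$ with
$\|u\|\le B$ has $L_f(u)\le2/q$. So with probability at least $1-\delta$, the
LTF $f^*(x)=\sign(v\cdot x)$ satisfies
\[
\dist(f,f^*)=2\Pr[f(x)\ne f^*(x)]\le38/q\le\eps,
\]
and $\|v\|=O(\sqrt n\,T^3)$. This proves Theorem~\ref{thm:main}. Any successful
run on the input $\vec\alpha=\chow_f$ provides the vector required by
Theorem~\ref{thm:lowwt}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:chow}]
Take $w$ from Theorem~\ref{thm:struct} and write $z=f(x)\,w\cdot x$. By
\eqref{eq:ell}, $1\le z+\ell(z)$. Multiplying by
$|f(x)-g(x)|=f(x)(f(x)-g(x))\in[0,2]$ gives
\[
|f(x)-g(x)|\le(f(x)-g(x))\,w\cdot x+2\ell(z).
\]
Taking expectations,
\[
\dist(f,g)\le w\cdot(\chow_f-\chow_g)+2L_f(w)\le B_k\cdot\dchow(f,g)+2^{2-k}.
\]
For the second assertion, let $k$ be the largest integer with
$2^kB_k\le1/\gamma$. Then $k=\Theta(\log(1/\gamma)/\log\log(1/\gamma))$ and
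$\dist(f,g)\le5\cdot2^{-k}$.
\end{proof}

\section{Conclusions and Open Problems}\label{sec:concl}

The reconstruction algorithm, the weight bound and the robust Chow theorem all
follow from the existence of a short vector of small loss. Two questions raised
in \cite{DDFS14,DK19} are not settled by our argument.
\begin{itemize}
\item Can the Chow Parameters Problem be solved in time $\poly(n/\eps)$ when the
parameters are given to high precision? The norm bound $k^{O(k)}$ in
Theorem~\ref{thm:struct} is best possible, since a smaller one would improve
Theorem~\ref{thm:lowwt}. An algorithm of this speed would therefore need to
avoid a polynomial dependence on the norm.
\item Does a quasi-polynomial robust Chow theorem hold for polynomial threshold
functions of fixed degree? The shortening step uses little beyond integrality
and a tail bound, but our proof of Lemma~\ref{lem:dioph} relies on linearity.
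\end{itemize}

\begin{thebibliography}{DDFS14}

\bibitem[AHW95]{AHW95}
P.~Auer, M.~Herbster and M.~Warmuth.
Exponentially many local minima for single neurons.
In \emph{NIPS}, 1995.

\bibitem[Cho61]{Cho61}
C.~K. Chow.
On the characterization of threshold functions.
In \emph{Symposium on Switching Circuit Theory and Logical Design}, 1961.

\bibitem[DDFS14]{DDFS14}
A.~De, I.~Diakonikolas, V.~Feldman and R.~Servedio.
Nearly optimal solutions for the Chow Parameters Problem and low-weight
approximation of halfspaces.
\emph{J. ACM} 61(2), 2014. Theorem and section numbers refer to
arXiv:1206.0985.

\bibitem[DGK+20]{DGK+20}
I.~Diakonikolas, S.~Goel, S.~Karmalkar, A.~Klivans and M.~Soltanolkotabi.
Approximation schemes for ReLU regression.
In \emph{COLT}, 2020. arXiv:2005.12844.

\bibitem[DIM26]{DIM26}
I.~Diakonikolas, G.~Iakovidis and M.~Ma.
Near-optimal robust learning of halfspaces over the hypercube.
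arXiv:2612.31815, 2026.

\bibitem[DK19]{DK19}
I.~Diakonikolas and D.~Kane.
Degree-$d$ Chow parameters robustly determine degree-$d$ PTFs (and algorithmic
applications).
In \emph{STOC}, 2019. arXiv:1811.03491.

\bibitem[DS09]{DS09}
I.~Diakonikolas and R.~Servedio.
Improved approximation of linear threshold functions.
In \emph{CCC}, 2009.

\bibitem[Ess66]{Ess66}
C.~G. Esseen.
On the Kolmogorov--Rogozin inequality for the concentration function.
\emph{Z. Wahrscheinlichkeitstheorie verw. Gebiete} 5, 1966.

\bibitem[FT87]{FT87}
A.~Frank and \'E.~Tardos.
An application of simultaneous Diophantine approximation in combinatorial
optimization.
\emph{Combinatorica} 7, 1987.

\bibitem[Gol06]{Gol06}
P.~Goldberg.
A bound on the precision required to estimate a Boolean perceptron from its
average satisfying assignment.
\emph{SIAM J. Discrete Math.} 20, 2006.

\bibitem[Hal77]{Hal77}
G.~Hal\'asz.
Estimates for the concentration function of combinatorial number theory and
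probability.
\emph{Period. Math. Hungar.} 8, 1977.

\bibitem[H{\aa}s94]{Has94}
J.~H{\aa}stad.
On the size of weights for threshold gates.
\emph{SIAM J. Discrete Math.} 7, 1994.

\bibitem[Hoe63]{Hoe63}
W.~Hoeffding.
Probability inequalities for sums of bounded random variables.
\emph{J. Amer. Statist. Assoc.} 58, 1963.

\bibitem[OS11]{OS11}
R.~O'Donnell and R.~Servedio.
The Chow Parameters Problem.
\emph{SIAM J. Comput.} 40, 2011.

\bibitem[RV08]{RV08}
M.~Rudelson and R.~Vershynin.
The Littlewood--Offord problem and invertibility of random matrices.
\emph{Adv. Math.} 218, 2008.

\bibitem[Ser07]{Ser07}
R.~Servedio.
Every linear threshold function has a low-weight approximator.
\emph{Comput. Complexity} 16, 2007.

\bibitem[TTV09]{TTV09}
L.~Trevisan, M.~Tulsiani and S.~Vadhan.
Regularity, boosting, and efficiently simulating every high-entropy
distribution.
In \emph{CCC}, 2009.

\bibitem[TV09]{TV09}
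T.~Tao and V.~Vu.
Inverse Littlewood--Offord theorems and the condition number of random discrete
matrices.
\emph{Ann. of Math.} 169, 2009.

\bibitem[Zin03]{Zin03}
M.~Zinkevich.
Online convex programming and generalized infinitesimal gradient ascent.
In \emph{ICML}, 2003.

\end{thebibliography}

\end{document}
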